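\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{conv}{Convention}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Dv}{\check D}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\let\phi\varphi
\DeclareMathOperator{\Lie}{Lie}

\title{Algebraic Varieties and Period Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a variety carrying a polarizable integral variation of Hodge structure of level at least three, with period domain $D\subset\Dv$. Let $V\subset\Dv\times S$ be an irreducible variety which projects onto $S$, and whose codimension is at most the dimension of the period image in each $\Q$-simple factor. We prove that $V$ meets the graph of the period map in a Zariski dense set if and only if it meets $D\times S$. No freeness hypothesis is needed, and the bounds on the level and on the codimension are both sharp. For instance, the period vectors of marked quintic threefolds are Zariski dense in every irreducible subvariety of $\PP^{203}$ of codimension at most $101$.
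\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a smooth connected complex quasi-projective variety and let $\mathbb V$ be a polarizable integral variation of Hodge structure on $S$ with infinite monodromy. Let $\bG=\bG_1\times\dots\times\bG_r$ be the adjoint group of its connected algebraic monodromy group, written as a product of $\Q$-simple factors, and put $G:=\bG(\R)^+$. On the universal cover $\pi\colon\widetilde S\to S$ we have the period map
\[\phi=(\phi_1,\dots,\phi_r)\colon\widetilde S\to D=D_1\times\dots\times D_r,\]
where $D$ is a $G$-orbit of Hodge structures. It is open in its compact dual $\Dv$, a flag variety of $\bG(\C)$. Fix any arithmetic subgroup $\Gamma\subset\bG(\Q)\cap G$, and let
\[E:=\{(\gamma\phi(t),\pi(t)):\gamma\in\Gamma,\ t\in\widetilde S\}\subset D\times S\]
be the graph of the multivalued period map. We write $\kappa\ge1$ for the smallest of the generic ranks of $\phi_1,\dots,\phi_r$. When $\bG$ is $\Q$-simple, $\kappa$ is the dimension of the period image.

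The \emph{existential closedness problem} (ECP) asks which algebraic varieties $V\subset\Dv\times S$ contain a Zariski dense set of points of $E$. It is the converse of the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT19}. That theorem explains the components of $V\cap E$ which are larger than a dimension count predicts, and ECP asks whether the predicted components exist. Eterovi\'c and Zhao \cite{EZ} posed the problem for Shimura varieties and solved it for two families of varieties $V$.

A point of $D$ puts a Hodge structure of weight zero on each $\Lie\bG_i$. Following Baldi, Klingler and Ullmo \cite{BKU24}, we say that $\mathbb V$ has \emph{level at least three} if each of these has a non-zero component of type $(k,-k)$ for some $k\ge3$. Shimura varieties have level one, whereas the families of smooth hypersurfaces of dimension $n\ge3$ and degree at least $n+2$ have level at least three. Our first main result solves ECP in level at least three. The only obstruction is the obvious one.

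\begin{thm}\label{thm:main}
Suppose that $\mathbb V$ has level at least three. Let $V\subset\Dv\times S$ be an irreducible closed algebraic subvariety of codimension at most $\kappa$ which projects onto $S$. Then $V\cap E$ is Zariski dense in $V$ if and only if $V$ meets $D\times S$. Moreover, the projection of $V\cap E$ to $S$ is Euclidean dense in the projection of $V\cap(D\times S)$.
\end{thm}

The statement fails in codimension $\kappa+1$, and it fails for some variations of level one and two (Examples \ref{ex:codim} and \ref{ex:level}). Varieties which do not project onto $S$ are treated in Corollary \ref{cor:free}. For complete intersections even the obvious obstruction disappears, and we obtain an analogue of B\'ezout's theorem.

\begin{cor}\label{cor:bezout}
Suppose that $\mathbb V$ has level at least three, and fix a projective embedding of $\Dv$. Let $F_1,\dots,F_\kappa$ be arbitrary homogeneous polynomials of positive degree whose coefficients are regular functions on $S$. Then the solutions $(x,s)\in E$ of $F_1=\dots=F_\kappa=0$ project to a Euclidean dense subset of $S$.
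\end{cor}

\subsection{Subvarieties of the period domain}
Our second main result concerns subvarieties of $\Dv$ alone. It explains why Theorem \ref{thm:main} needs no counterpart of the freeness conditions of \cite{EZ}: in this range of dimensions, every subvariety meeting $D$ is free in a strong topological sense.

\begin{thm}\label{thm:dense}
Suppose that $\mathbb V$ has level at least three. If $Z\subset\Dv$ is an irreducible closed subvariety of codimension at most $\kappa$ which meets $D$, then the image of $Z\cap D$ in $\Gamma\bs D$ is Euclidean dense.
\end{thm}

\subsection{Earlier work on ECP}
Problems of this kind go back to Zilber's conjectures on the exponential function \cite{Zil05}. For the $j$-function, Eterovi\'c and Herrero \cite{EH21} treated varieties with a dominant projection to the domain, and Gallinaro \cite{Gal} treated products of a M\"obius variety with an arbitrary variety. Both results were extended to Shimura varieties in \cite{EZ}. Recently Aslanyan \cite{Asl26} solved the problem for the $j$-function on $\C\setminus\R$. For general period maps, Eterovi\'c and Scanlon \cite{ES} and Khelifa and Urbanik \cite{KU} construct likely intersections with special subvarieties. They translate by rational points of the group, which are dense in its real points, while for ECP only the discrete group $\Gamma$ is available. Our results do not apply in level one, so they do not decide the conjecture made in \cite{EZ} for Shimura varieties.

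Several of our tools come from earlier work. Moving an equation by $\Gamma$ and recovering solutions from a limiting equation is the method of \cite{EH21,Gal,EZ,Asl26}. Using Ax--Schanuel to make an intersection stable under perturbation is the method of \cite{AK22,ES,KU,Asl26}. The role of level three was discovered in \cite{BKU24}, where it is shown that typical Hodge loci do not exist in that range; Lemmas \ref{lem:subalgebra} and \ref{lem:generate} are variants of arguments given there. The positivity of Hodge norms in horizontal directions goes back to Griffiths and Schmid \cite{GS69}, and \S\ref{subsec:cusps} adapts the drift argument of Eskin and Margulis \cite{EM04}. The main new ingredient is a maximum principle for Hodge norms on arbitrary, non-horizontal subvarieties of codimension at most $\kappa$ (Proposition \ref{prop:max}).

\subsection{Structure of the article}
In \S\ref{sec:domains} we set up coordinates and norms on $D$, and derive from Ax--Schanuel some restrictions on graded Lie subalgebras. In \S\ref{sec:norms} we prove the maximum principle, and show that Hodge norms can be made large on a subvariety without entering the cusps of $\Gamma\bs D$. In \S\ref{sec:limits} we deduce that some limit of $\Gamma$-translates of the subvariety has a large stabilizer, to which a theorem of Shah and Weiss applies. This proves Theorem \ref{thm:dense}. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and \S\ref{sec:consequences} contains its corollaries and the examples.

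\section{Period Maps and Period Domains}\label{sec:domains}
\subsection{Gradings and coordinates}
We refer to \cite{CMP17} for the basic theory. Let $\g:=\Lie G$. A point $x\in D$ defines a grading $\g_\C=\bigoplus_k\g^k$, where $\g^k$ is the component of type $(k,-k)$, and $\overline{\g^k}=\g^{-k}$. The stabilizer of $x$ in $\bG(\C)$ has Lie algebra $\g^{\ge0}$, so $X\mapsto\exp(X)x$ identifies $\g^{<0}$ with a Zariski open neighborhood of $x$ in $\Dv$. The subspace $\g^{\ge-1}/\g^{\ge0}$ defines a $\bG(\C)$-invariant subbundle of the tangent bundle of $\Dv$, called the \emph{horizontal} bundle. By Griffiths transversality it contains the image of $d\phi$.

The even and odd parts of the grading give a Cartan decomposition $\g=\mf k\oplus\mf p$. The corresponding maximal compact subgroup $K$ contains the stabilizer of $x$ in $G$. If $\beta$ is the Killing form, then $\beta(X,\overline X)$ is definite on each $\g^k$. Hence a graded subalgebra $\mf m\subset\g_\C$ which is stable under conjugation satisfies $\g_\C=\mf m\oplus\mf m^\perp$ and $[\mf m,\mf m^\perp]\subset\mf m^\perp$, and $\mf m^\perp$ is also graded and stable under conjugation.

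Write $\g^{<0}=\mf o\oplus\mf e$ and $X=X_o+X_e$ for the decomposition into odd and even degrees. Every point of $D$ lies in $\exp(A)Kx$ for a unique $A\in\mf p$. For small $X\in\g^{<0}$, let $A(X)\in\mf p$ be the element attached in this way to $\exp(X)x$.

\begin{lem}\label{lem:chart}
We have $A(X)=a+\overline a+O(|X|^3)$, where
\[a=X_o-\tfrac12[X_o,X_e]+[X_e,\overline{X_o}]^{<0}\]
and the superscript denotes the projection to $\g^{<0}$.
\end{lem}
\begin{proof}
Write $\exp(X)x=\exp(A)\exp(C)x$, where $A=A(X)$ and where $C\in\mf k$ is small and has no component of degree zero. Both are real analytic in $X$. The Baker--Campbell--Hausdorff formula for $\exp(-X)\exp(A)\exp(C)$ gives
\[-X+A+C+\tfrac12\bigl([A,C]-[X,A+C]\bigr)\in\g^{\ge0}+O(|X|^3).\]
So the linear terms of $A$ and $C$ are $X_o+\overline{X_o}$ and $X_e+\overline{X_e}$. If $A_2$ is the quadratic term of $A$, then the quadratic terms of odd degree give
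\[A_2+\tfrac12[X_o,X_e]+\tfrac12[\overline{X_o},\overline{X_e}]-[X_e,\overline{X_o}]\in\g^{\ge0}.\]
This determines $A_2^{<0}$, and $A_2$ is the sum of $A_2^{<0}$ and its conjugate.
\end{proof}

\subsection{Hodge norms}
By a \emph{representation} we mean a finite-dimensional real algebraic representation $U$ of $\bG$. Fix a base point $o\in D$, and an inner product on $U$ for which the subspaces $\mf k$ and $\mf p$ attached to $o$ act by skew-symmetric and symmetric operators respectively. The \emph{Hodge norms} are defined by $\|v\|_{go}:=\|g^{-1}v\|_o$ for $g\in G$. They satisfy $\|gv\|_{gx}=\|v\|_x$, and the same symmetry properties hold at every $x\in D$. For the Hermitian extension $\la\cdot,\cdot\ra$ to $U_\C$ of the inner product at $x$, the adjoint of $X\in\g^k$ is therefore $\pm\overline X$. The grading of $\g_\C$ comes from a cocharacter of the adjoint group $\bG_\C$, so we also have a grading $U_\C=\bigoplus_jU^j$ with $\g^kU^j\subset U^{j+k}$.

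Fix a $G$-invariant Riemannian distance $d$ on $D$. For each representation there is a constant $L$ such that all the functions $x\mapsto\log\|v\|_x$, $v\neq0$, are $L$-Lipschitz.

\subsection{Consequences of Ax--Schanuel}
Let $B\subset S$ be a small open ball, and write $\phi\colon B\to D$ also for a branch of the period map. We call $t\in B$ \emph{generic} if its Mumford--Tate group is the generic one and every $\phi_i$ has maximal rank at $t$. The remaining points form a countable union of proper closed analytic subsets of $B$.

Recall that a weak Mumford--Tate subdomain of $D$ is an orbit $\mathbf M(\R)^+h\subset D$, where $\mathbf M$ is a normal $\Q$-subgroup of the Mumford--Tate group of $h$. We use the following local form of \cite[Theorem 1.1]{BT19}.

\begin{thm}[Ax--Schanuel]\label{thm:AS}
Let $Y\subset\Dv\times S$ be a closed algebraic subset of pure codimension $c$, and let $T$ be an irreducible component of $Y_\phi:=\{t\in B:(\phi(t),t)\in Y\}$. If $\dim T>\dim S-c$, then $\phi(T)$ lies in a proper weak Mumford--Tate subdomain of $D$.
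\end{thm}

\begin{cor}\label{cor:AS}
If $t\in Y_\phi$ is generic, then $\dim_tY_\phi\le\dim S-\min(c,\kappa)$.
\end{cor}
\begin{proof}
Let $T$ be a component through $t$ with $\dim T>\dim S-c$, so that $\phi(T)\subset\mathbf M(\R)^+h\subsetneq D$. The Mumford--Tate group of $h$ contains that of $\phi(t)$, so it is the generic one. The connected algebraic monodromy group is also normal in the generic Mumford--Tate group \cite{And92}. Hence $\mathbf M(\R)^+h$ is a fiber of the projection of $D$ to a non-empty product of factors $D_i$. Thus some $\phi_i$ is constant on $T$, and $\dim T\le\dim S-\kappa$.
\end{proof}

\begin{lem}\label{lem:subalgebra}
Let $x\in D$, and let $\mf n\subset\g^{<0}$ be a graded subalgebra which does not contain $\g^{\le-2}$. Then $\mf n^{-1}$ has codimension at least $\kappa$ in $\g^{-1}$.
\end{lem}
\begin{proof}
Let $m$ be this codimension. The smooth locally closed subvariety $Y:=\exp(\mf n)x$ of $\Dv$ has codimension $c>m$. By homogeneity, at every point of every translate $gY$ with $g\in\bG(\C)$, the horizontal vectors tangent to $gY$ have codimension $m$ among all horizontal vectors.

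The set $I:=\{(g,t)\in\bG(\C)\times B:\phi(t)\in gY\}$ is a non-empty manifold and $I\to B$ is a submersion, because $\bG(\C)$ is transitive on $\Dv$. At $(g,t)$, the kernel of the differential of $I\to\bG(\C)$ consists of the tangent vectors to $B$ which $d\phi$ sends into the tangent space of $gY$. By Griffiths transversality it has dimension at least $\dim S-m$. Choose $(g,t)$ in the open set where this differential has maximal rank, with $t$ generic. By the constant rank theorem, $\dim_t\phi^{-1}(gY)\ge\dim S-m$. Corollary \ref{cor:AS}, applied to $g\overline Y\times S$, now gives $\min(c,\kappa)\le m$. Hence $\kappa\le m$.
\end{proof}

Applying the lemma to the subalgebra generated by $\g^{-1}$, we recover the known fact (see \cite{Rob14,BKU24}) that
\begin{equation}\label{eq:generated}
\g^{<0}\text{ is generated by }\g^{-1}.
\end{equation}

\begin{conv}
From now on, except in Example \ref{ex:level}, $\mathbb V$ has level at least three. We let $N\subset G$ be the product of those simple factors of $G$ whose complexified Lie algebra is non-zero in degree $3$. These factors are non-compact, and by \eqref{eq:generated} each $\bG_i(\R)$ contains at least one of them. By strong approximation \cite[Theorem 7.12]{PR94}, it follows that $N\Gamma$ is dense in $G$.
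\end{conv}

\begin{lem}\label{lem:generate}
The subalgebra of $\g_\C$ generated by $\g^{\pm2}$ and $\g^{\pm3}$ contains $\Lie N$.
\end{lem}
\begin{proof}
Let $\mf a$ be the complexified Lie algebra of a simple factor of $N$, and let $\mf h$ be generated by $\mf a^{\pm2}$ and $\mf a^{\pm3}$. It is normalized by $\mf a^0$. Let $\mf r$ be the orthogonal complement of the subalgebra $\mf h+\mf a^0$ in $\mf a$. Since $\mf r^0=\mf r^{\pm2}=0$, the space $\mf h^1+\mf h^{-1}$ commutes with $\mf r^1+\mf r^{-1}$. So the subalgebra $\mf i\subset\mf h$ generated by $\mf h^{\pm1}$ is normalized by $\mf a^0$ and by $\mf a^{\pm1}=\mf h^{\pm1}\oplus\mf r^{\pm1}$. By \eqref{eq:generated} it is an ideal of $\mf a$. It is non-zero, because $[\mf a^3,\mf a^{-2}]\subset\mf h^1$ and
\[\beta([\mf a^3,\mf a^{-2}],\mf a^{-1})=\beta(\mf a^3,[\mf a^{-2},\mf a^{-1}])=\beta(\mf a^3,\mf a^{-3})\ne0.\]
As $\mf i$ is stable under conjugation, $\mf i=\mf a$.
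\end{proof}

\section{Hodge Norms on Subvarieties}\label{sec:norms}
\subsection{A maximum principle}
Hodge norms are not plurisubharmonic on $D$, and they are constant on the compact subvarieties $Kx$. Nevertheless, they satisfy a maximum principle on subvarieties of small codimension.

\begin{prop}\label{prop:max}
Let $Z\subset\Dv$ be a closed algebraic subset whose components have codimension at most $\kappa$. Let $w_1,\dots,w_n$ be vectors in a representation $U$, none of them fixed by $N$, and let $t_1,\dots,t_n\ge0$ have sum $1$. Then the function
\[u(y):=\sum_it_i\log\|w_i\|_y\]
does not attain a maximum on $Z\cap D$.
\end{prop}
\begin{proof}
We may assume that all $t_i$ are positive. Suppose that a maximum is attained at $x$. We use the gradings and the inner product attached to $x$, and scale the $w_i$ to have norm $1$, so that $u(x)=0$. Put
\[\mf l:=\{A\in\g_\C:Aw_i=0\text{ for all }i\},\qquad \mf s:=\{A\in\g_\C:Aw_i\in\C w_i\text{ for all }i\},\]
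and $\mf m:=\bigoplus_k(\mf l\cap\g^k)$. These subalgebras are stable under conjugation, and nilpotent elements of $\mf s$ lie in $\mf l$. By Lemma \ref{lem:generate},
\begin{equation}\label{eq:notboth}
\mf m\text{ does not contain }\g^{-2}\oplus\g^{-3}.
\end{equation}
For $A\in\mf p$, the value of $u$ on $\exp(A)Kx$ is
\[f(A):=\sum_it_i\log\|e^{-A}w_i\|_x=-\ell(A)+q(A)+O(|A|^3),\]
where
\[\ell(A):=\sum_it_i\la Aw_i,w_i\ra,\qquad q(A):=\sum_it_i\bigl(\|Aw_i\|_x^2-\la Aw_i,w_i\ra^2\bigr).\]
By Cauchy--Schwarz $q(A)\ge0$, with equality exactly when $A\in\mf s$. Diagonalizing $A$, we also see that $\tau\mapsto f(\tau A)$ is convex on $\R$, and strictly convex unless $A\in\mf s$.

\smallskip
\emph{Step 1: $\mf l\cap\mf o$ has codimension at most $\kappa$ in $\mf o$.}
For $X\in\mf o$, Lemma \ref{lem:chart} gives $A(X)=X+\overline X+O(|X|^3)$. So the Levi form at $0$ of the function $X\mapsto u(\exp(X)x)$ on $\mf o$ is
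\[\tfrac12\bigl(q(X+\overline X)+q(iX-i\overline X)\bigr).\]
It is non-negative, and it vanishes only if $X\in\mf s$, that is, only if $X\in\mf l$. If the claim were false, this function would be strictly plurisubharmonic near $0$ on a subspace of dimension $\kappa+1$. The preimage of $Z$ in that subspace has positive dimension at $0$, so the function could not have a maximum on it at $0$.

\smallskip
\emph{Step 2: $\mf m^{-1}\subset\g^{-1}$ and $\mf l\cap\mf o\subset\mf o$ both have codimension exactly $\kappa$, and $\mf m$ contains $\g^{\pm k}$ for all odd $k\ge3$.}
Let $v:=(w_1,\dots,w_n)\in U^{\oplus n}$, with graded components $v^j$. A homogeneous element of $\g_\C$ lies in $\mf m$ if and only if it kills every $v^j$. By \eqref{eq:notboth} there is a largest $j$ with $\g^{\le-2}v^j\ne0$. Lemma \ref{lem:subalgebra} applies to the annihilator $\mf n$ of $v^j$ in $\g^{<0}$. Together with Step 1, it gives
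\[\kappa\le\dim(\g^{-1}/\mf n^{-1})\le\dim(\g^{-1}/\mf m^{-1})\le\dim(\mf o/(\mf l\cap\mf o))\le\kappa.\]
Hence equality holds throughout, $\mf n^{-1}=\mf m^{-1}$, and $\mf o=\g^{-1}+(\mf l\cap\mf o)$.

Now let $X\in\g^{-k}$ with $k\ge3$ odd. There is $Y\in\g^{-1}$ with $Xv=Yv$. In degree $j-1$ this reads $Xv^{j-1+k}=Yv^j$, and the left side vanishes by the choice of $j$. So $Y\in\mf n^{-1}=\mf m^{-1}$, and $Xv=Yv=0$.

\smallskip
Put $\mf q:=\mf m^\perp$. By Step 2, the odd part of $\mf q$ is $\mf q^1\oplus\mf q^{-1}$, and $\dim\mf q^1=\kappa$. By \eqref{eq:notboth} we can choose a non-zero $\lambda\in\mf q^2$.

\smallskip
\emph{Step 3: $[\lambda,\mf m^{-1}]=\mf q^1$.}
The left side is contained in the right side. If it were smaller, there would be a non-zero $Y\in\mf q^{-1}$ with $\beta(\lambda,[X,Y])=\beta([\lambda,X],Y)=0$ for all $X\in\mf m^{-1}$. Since $\lambda$ is also orthogonal to $[\mf m^{-1},\mf m^{-1}]$, the space
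\[(\mf m^{-1}\oplus\C Y)\oplus(\lambda^\perp\cap\g^{-2})\oplus\g^{\le-3}\]
would be a graded subalgebra. It does not contain $\g^{-2}$ and it has codimension $\kappa-1$ in degree $-1$, which contradicts Lemma \ref{lem:subalgebra}.

\smallskip
\emph{Step 4: $u$ is constant on $Z\cap D$, and $Z\cap D\subset\exp(\mf s\cap\mf p)Kx$.}
The formula for $\ell$ defines a complex linear form on $\g_\C$. It vanishes on $\mf m$. It also vanishes on $[\mf m,\g_\C]$, because the elements of $\mf m$ and their adjoints kill the $w_i$. By Step 3 and conjugation, $\mf m+[\mf m,\g_\C]$ contains $\mf q^{\pm1}$, and hence all of $\mf p$. So $0$ is a critical point of $f$. By convexity $f(A)\ge0$ for all $A\in\mf p$, with equality only if $A\in\mf s$. As $u\le0$ on $Z\cap D$, the claim follows.

\smallskip
\emph{Step 5: conclusion.}
By Step 4 every point of $Z\cap D$ is a maximum, so we may assume that $x$ was chosen to be a smooth point of $Z$. We have $A(X)\in\mf s$ whenever $X$ is small and $\exp(X)x\in Z$. Let $X\in\g^{<0}$ be tangent to $Z$ at $x$. Applying the linear term of Lemma \ref{lem:chart} to $X$ and to $iX$, we get $X_o\in\mf s$, and so $X_o\in\mf l$. Thus $T_xZ\subset(\mf l\cap\mf o)\oplus\mf e$. The right side has codimension $\kappa$, so the two spaces are equal.

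For any $Y\in\mf m^{-1}$ we can therefore find a holomorphic germ $X\colon(\C^2,0)\to\g^{<0}$ with linear term $\sigma Y+\tau\overline\lambda$ such that $\exp(X(\sigma,\tau))x\in Z$. Every Taylor coefficient of $A(X(\sigma,\tau))$, as a series in $\sigma,\overline\sigma,\tau,\overline\tau$, lies in $\mf s$. In Lemma \ref{lem:chart} the first two terms of $a$ are holomorphic, and the third is $\tau\overline\sigma[\overline\lambda,\overline Y]$ up to terms of order three, since $[\overline\lambda,\overline Y]\in\g^{-1}$. So the coefficient of $\sigma\overline\tau$ in $A(X(\sigma,\tau))$ is $[\lambda,Y]$. This is a nilpotent element of $\mf s\cap\g^1$, hence it lies in $\mf m$. Step 3 now gives $\mf q^1\subset\mf m$, so $\mf q^1=0$. This contradicts $\dim\mf q^1=\kappa\ge1$.
\end{proof}

\subsection{Uniform growth}
We will take limits of subvarieties in Chow varieties, with their Euclidean topology. Recall that the effective cycles of given dimension and degree on a projective variety form a projective variety, and that the supports $|Z_\nu|$ of a convergent sequence of cycles converge in the Hausdorff metric to the support of the limit. Since $\bG(\C)$ is connected, it preserves degrees and acts algebraically on the Chow varieties of $\Dv$.

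\begin{prop}\label{prop:growth}
Let $Z\subset\Dv$ be an irreducible closed subvariety of codimension at most $\kappa$, and let $\mathcal W\subset\PP(U)$ be a compact $G$-invariant set with no $N$-fixed point. For all $n$ and all $M>0$ there is $R>0$ with the following property. Given $x\in Z\cap D$, points $[w_1],\dots,[w_n]\in\mathcal W$ and $t_1,\dots,t_n\ge0$, there is $y\in Z\cap D$ with $d(x,y)\le R$ and
\[\sum_it_i\bigl(\log\|w_i\|_y-\log\|w_i\|_x\bigr)\ge M\sum_it_i.\]
\end{prop}
\begin{proof}
Consider the pairs $(Z',u)$, where $Z'$ is a cycle through $o$ with the dimension and degree of $Z$, and $u$ is a function as in Proposition \ref{prop:max} with $[w_i]\in\mathcal W$ and $\|w_i\|_o=1$. Every sequence of such pairs has a subsequence along which the cycles converge and the functions converge locally uniformly, and the limit is again such a pair.

Suppose that the statement fails for $R=1,2,\dots$, at points $x_1,x_2,\dots$. Normalize the weights, translate $x_\nu$ to $o$ by an element of $G$, and pass to a limit. We obtain a pair $(Z',u)$ with $u\le M$ on $|Z'|\cap D$. Choose $y_\nu\in|Z'|\cap D$ such that $u(y_\nu)$ tends to the supremum of $u$ on this set. Translate $y_\nu$ to $o$, subtract the constant $u(y_\nu)$, and pass to a limit again. We obtain a pair $(Z'',u'')$ with $u''\le0=u''(o)$ on $|Z''|\cap D$. This contradicts Proposition \ref{prop:max}.
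\end{proof}

\subsection{Behavior near the cusps}\label{subsec:cusps}
When $\Gamma\bs D$ is compact, the next statement follows at once from Proposition \ref{prop:growth}. In general we have to lengthen the short lattice vectors together with $v$.

\begin{prop}\label{prop:recurrence}
Let $Z\subset\Dv$ be an irreducible closed subvariety of codimension at most $\kappa$ which meets $D$, and let $v$ be a vector in a representation which is not fixed by $N$. Then there is a sequence $x_\nu\in Z\cap D$ whose image in $\Gamma\bs D$ is relatively compact and such that $\|v\|_{x_\nu}\to\infty$.
\end{prop}

We need some notation. Let $n:=\dim\g$ and let $\Lambda\subset\g_\Q$ be a $\Gamma$-stable lattice. Let $\mu_1(x)\le\dots\le\mu_n(x)$ be the logarithms of its successive minima for $\|\cdot\|_x$, and put
\[\delta_k:=\mu_{k+1}-\mu_k,\qquad\delta:=\mu_n-\mu_1=\sum_{k<n}\delta_k.\]
If $\delta_k(x)>0$, the lattice vectors of norm less than $e^{\mu_{k+1}(x)}$ span a subspace $W_k(x)\subset\g$ of dimension $k$. Let $w_k(x)$ be a generator of $\bigwedge^k(\Lambda\cap W_k(x))$. The covolume of $\Lambda$ does not depend on $x$, so Minkowski's second theorem gives
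\begin{equation}\label{eq:minkowski}
\sum_{i\le n}\mu_i(x)=O(1),\qquad\log\|w_k(x)\|_x=\sum_{i\le k}\mu_i(x)+O(1),
\end{equation}
uniformly in $x$. In particular $|\mu_i|\le\delta+O(1)$. By Mahler's criterion, a subset of $D$ on which $\delta$ is bounded has relatively compact image in $\Gamma\bs D$ (see \cite[Chapter X]{Rag72}).

\begin{lem}\label{lem:short}
There are $T_0>0$ and a compact $G$-invariant set $\mathcal W_0\subset\PP(\bigwedge\g)$ with no $N$-fixed point, such that $[w_k(x)]\in\mathcal W_0$ whenever $\delta_k(x)>T_0$.
\end{lem}
\begin{proof}
Let $\mf a$ run over the simple ideals of $\g$. Take for $\mathcal W_0$ the set of Pl\"ucker points of the subspaces $\bigoplus W_{\mf a}$, with $W_{\mf a}\subset\mf a$, such that $0\ne W_{\mf a}\ne\mf a$ for some $\mf a\subset\Lie N$. It is a finite union of products of Grassmannians, it is $G$-invariant, and $N$ fixes none of its points.

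The algebra $\operatorname{End}_{\bG}(\g_\Q)$ is a product of number fields, one for each $\bG_i$. Choose a $\Q$-basis of it which preserves $\Lambda$. Its elements commute with $G$, so their operator norms do not depend on $x$. If $\delta_k(x)$ is large, they therefore preserve $W:=W_k(x)$. It follows that $W=\bigoplus(W\cap\mf a)$, and that $\dim(W\cap\mf a)/\dim\mf a$ depends only on the factor $\bG_i$ to which $\mf a$ belongs.

Suppose moreover that $[w_k(x)]\notin\mathcal W_0$. Since every $\bG_i$ contributes a factor to $N$, the subspace $W$ is then one of the finitely many ideals of $\g$. So $w_k(x)$ belongs to a fixed finite set of non-zero $G$-invariant vectors, and $\|w_k(x)\|_x$ is bounded below. But \eqref{eq:minkowski} gives $\log\|w_k(x)\|_x\le-\frac{k(n-k)}n\delta_k(x)+O(1)$. Hence $\delta_k(x)$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:recurrence}]
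The $N$-fixed vectors form a subrepresentation. Projecting to a complement, we may assume that $v$ is a non-zero vector of a representation $U$ with no non-zero $N$-fixed vector. Let $L$ be a Lipschitz constant for the logarithms of the Hodge norms on $U$ and $\g$. The $\mu_i$ are then $L$-Lipschitz too. Put $\Psi:=\frac12\sum_i\mu_i^2$.

Let $R>0$, let $T:=\max(T_0,2LR)$, and suppose that $d(x,y)\le R$. For a function $h$ write $\Delta h:=h(y)-h(x)$, and evaluate all other quantities at $x$. Put $P_k:=\sum_{i\le k}\Delta\mu_i$. Summation by parts gives
\[\Delta\Psi=\sum_i\mu_i\Delta\mu_i+O_R(1)=\mu_nP_n-\sum_{k<n}\delta_kP_k+O_R(1).\]
Let $I:=\{k:\delta_k(x)>T\}$. For $k\in I$ we have $\delta_k(y)>0$ and $W_k(y)=W_k(x)$, because $T\ge2LR$. With $w_k:=w_k(x)$, equation \eqref{eq:minkowski} then gives $P_k=\Delta\log\|w_k\|+O(1)$. It also gives $P_n=O(1)$. For $k\notin I$ we have $\delta_kP_k=O_R(1)$. Altogether,
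\begin{equation}\label{eq:drift}
\Delta\Psi\le-\sum_{k\in I}\delta_k\,\Delta\log\|w_k\|+C\delta+C_R,
\end{equation}
where the constants do not depend on $x$ or $y$, and $C$ does not depend on $R$.

Now take for $R$ the radius given by Proposition \ref{prop:growth} for $n$ vectors, $M:=C+1$ and $\mathcal W:=\mathcal W_0\cup\PP(U)\subset\PP(\bigwedge\g\oplus U)$. Let $b>0$. Given $x\in Z\cap D$, apply that proposition to the vectors $w_k$ for $k\in I$, with weights $\delta_k$, and to $v$, with weight $b$. We find $y\in Z\cap D$ with $d(x,y)\le R$ and
\[\sum_{k\in I}\delta_k\,\Delta\log\|w_k\|+b\,\Delta\log\|v\|\ge M(\delta-nT+b).\]
Fix $b$ with $M(b-nT)\ge C_R+1$, and put $h:=b\log\|v\|-\Psi$. By \eqref{eq:drift} we get $h(y)\ge h(x)+\delta(x)+1$.

Iterating, we obtain a sequence $x_0,x_1,\dots$ in $Z\cap D$ with steps of length at most $R$, such that for all $m$
\[h(x_0)+\sum_{i<m}\bigl(\delta(x_i)+1\bigr)\le h(x_m)\le b\log\|v\|_{x_m}\le b\log\|v\|_{x_0}+bLRm.\]
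Hence $\|v\|_{x_m}\to\infty$, and $\delta(x_m)$ is bounded along a subsequence.
\end{proof}

\section{Limits of Arithmetic Translates}\label{sec:limits}
\subsection{Epimorphic subgroups}
An algebraic subgroup $\mathbf F$ of a linear algebraic group $\mathbf L$ is \emph{epimorphic} if, in every representation of $\mathbf L$, all $\mathbf F$-fixed vectors are $\mathbf L$-fixed. Given a connected $\R$-subgroup $\mathbf F\subset\bG_\R$, let $\mathbf L$ be the group of elements of $\bG_\R$ which fix all $\mathbf F$-fixed vectors in all representations of $\bG_\R$. This is the \emph{observable hull} of $\mathbf F$. It is a connected $\R$-subgroup in which $\mathbf F$ is epimorphic \cite{BB92}. We will apply to it the following theorem, whose proof rests on Ratner's work.

\begin{thm}[{Shah--Weiss \cite[Corollary 1.3]{SW00}}]\label{thm:SW}
Let $\mathbf F\subset\mathbf L\subset\bG_\R$ be connected algebraic $\R$-subgroups with $\mathbf F$ epimorphic in $\mathbf L$. Then every closed $\mathbf F(\R)^+$-invariant subset of $G/\Gamma$ is $\mathbf L(\R)^+$-invariant.
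\end{thm}

\subsection{Proof of Theorem \ref{thm:dense}}
We prove a stronger statement, in which further data are carried along with the subvariety $Z$.

\begin{prop}\label{prop:limit}
Let $\mathcal C_1$ be a Chow variety of cycles of codimension at most $\kappa$ on $\Dv$, and let $\mathcal C_2$ be any projective variety with an algebraic action of $\bG(\C)$. Let $\mathcal C^\circ\subset\mathcal C_1\times\mathcal C_2$ be the set of points whose first entry has support meeting $D$. For every $\omega\in\mathcal C^\circ$ there is $\omega'\in\mathcal C^\circ$ such that
\[G\omega'\subset\overline{\Gamma\omega},\]
where the closure is taken in the Euclidean topology.
\end{prop}
\begin{proof}
Choose $\omega'\in\overline{\Gamma\omega}\cap\mathcal C^\circ$ whose $G$-orbit has the smallest possible dimension. Let $Z'$ be its first entry and $H\subset G$ its stabilizer. The orbit $G\omega'$ is semialgebraic. So it is locally closed, the map $G/H\to G\omega'$ is a homeomorphism, and all other orbits in its closure have smaller dimension. The group $H$ has finitely many components, and $H^+=\mathbf F(\R)^+$ for a connected $\R$-subgroup $\mathbf F\subset\bG_\R$.

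We claim that every $\mathbf F$-fixed vector $v$ in a representation of $\bG$ is fixed by $N$. If not, apply Proposition \ref{prop:recurrence} to a component of $Z'$ which meets $D$. After passing to a subsequence, we get $x_\nu\in|Z'|\cap D$ and $\gamma_\nu\in\Gamma$ with
\[\|v\|_{x_\nu}\to\infty,\qquad\gamma_\nu x_\nu\to x\in D,\qquad\gamma_\nu\omega'\to\omega''.\]
The first entry of $\omega''$ passes through $x$, so $\omega''\in\overline{\Gamma\omega}\cap\mathcal C^\circ$. By minimality, $\omega''\in G\omega'$. Hence $\gamma_\nu=g_\nu h_\nu$, with $g_\nu$ bounded in $G$ and $h_\nu\in H$. The set $Hv$ is finite, so
\[\|v\|_{x_\nu}=\|g_\nu h_\nu v\|_{\gamma_\nu x_\nu}\]
is bounded. This contradiction proves the claim.

The claim says that the observable hull $\mathbf L$ of $\mathbf F$ satisfies $N\subset\mathbf L(\R)^+$. Consider the set
\[\{g\in G:g^{-1}\omega'\in\overline{\Gamma\omega}\}.\]
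It is closed, contains the identity, and is invariant under $H$ on the left and under $\Gamma$ on the right. By Theorem \ref{thm:SW} it contains $N\Gamma$. Since $N\Gamma$ is dense, it is all of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Take $\mathcal C_2$ to be a point and $\omega=Z$. We obtain a cycle $Z'$ meeting $D$ whose $G$-translates are all limits of $\Gamma$-translates of $Z$. Every point of $D$ lies on a $G$-translate of $Z'$, and hence in the closure of $\Gamma Z$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Since $E\subset D\times S$, the condition in the theorem is necessary. Conversely, let $B\subset S$ be a small ball such that $V$ meets $D\times B$, and let $V_0\subsetneq V$ be Zariski closed. We will find a point of $(V\setminus V_0)\cap E$ above $B$. This proves both density statements.

Let $c\le\kappa$ be the codimension of $V$. Choose a projective compactification $\overline S$ of $S$, and let $\overline V$ be the closure of $V$ in $\Dv\times\overline S$. Choose a closed algebraic subset $Y\subset\overline V$ of pure dimension $\dim V-1$ which contains $V_0$. As $V$ is irreducible and projects onto $S$, the projection of its open subset $V\cap(D\times B)$ has non-empty interior. So there is a generic point $s_0\in B$ such that the fiber of $V$ above $s_0$ has an irreducible component $Z\subset\Dv$ meeting $D$. By the fiber-dimension theorem, $Z$ has codimension at most $c$.

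Let $\bG(\C)$ act on $\Dv\times\overline S$ through the first factor, and apply Proposition \ref{prop:limit} to the triple of cycles $\omega=(Z,\overline V,Y)$. We obtain a triple $\omega'=(Z',V',Y')$ with $G\omega'\subset\overline{\Gamma\omega}$, and a point $x_0\in|Z'|\cap D$. The inclusion $Z\times\{s_0\}\subset\overline V$ is preserved by translations and limits, so $(x_0,s_0)\in|V'|$.

Consider an irreducible analytic component of $|V'|\cap(D\times B)$ through $(x_0,s_0)$. It has dimension $\dim V$, so it is not contained in $|Y'|$. Since $s_0$ is generic, its points above non-generic points of $B$ form a countable union of proper analytic subsets. It therefore contains a point $(x,t)\notin|Y'|$ with $t$ generic. Replacing $\omega'$ by a $G$-translate, we may assume that $x=\phi(t)$. We then have
\[p:=(\phi(t),t)\in|V'|\setminus|Y'|,\qquad\gamma_\nu\overline V\to V',\qquad\gamma_\nu Y\to Y'\]
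for some sequence $\gamma_\nu\in\Gamma$.

By Corollary \ref{cor:AS}, the intersection of $|V'|$ with the graph of $\phi\colon B\to D$ has dimension at most $\dim S-c$ at $p$. So the graph contains a germ of a submanifold $Q$ of dimension $c$ which meets $|V'|$ only at $p$. Choose local coordinates $(z',z'')\in\C^{\dim V}\times\C^c$ on $D\times B$, centered at $p$, in which $Q=\{z'=0\}$. Choose a small polydisk $P=P'\times P''$ around $p$ such that
\[|Y'|\cap\overline P=\varnothing,\qquad|V'|\cap(\overline{P'}\times\partial P'')=\varnothing.\]
For large $\nu$ the same conditions hold for $\gamma_\nu Y$ and $\gamma_\nu\overline V$, and $\gamma_\nu\overline V\cap P$ is non-empty. The projection $\gamma_\nu\overline V\cap P\to P'$ is then proper. Its fibers are compact analytic subsets of a polydisk, so they are finite. By Remmert's theorem its image is an analytic subset of dimension $\dim V=\dim P'$, so it is surjective.

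Thus $\gamma_\nu\overline V$ contains a point $(\phi(s),s)\in Q\cap P$, and this point does not lie on $\gamma_\nu Y$. Then $(\gamma_\nu^{-1}\phi(s),s)$ belongs to $(V\setminus V_0)\cap E$, and $s\in B$. \qed

\section{Consequences and Examples}\label{sec:consequences}
\subsection{Complete intersections and free varieties}
\begin{proof}[Proof of Corollary \ref{cor:bezout}]
Use the grading at $o$. Choose a non-zero $\lambda\in\g^3$, and let $\mf b$ be the kernel of $[\lambda,\cdot]\colon\g^{-1}\to\g^2$. Then $\mf b\oplus\g^{-2}\oplus(\lambda^\perp\cap\g^{-3})\oplus\g^{\le-4}$ is a graded subalgebra, so Lemma \ref{lem:subalgebra} gives $\kappa\le\dim\g^2$. The orbit $Ko\subset D$ is a projective subvariety of $\Dv$ with tangent space $\mf e$ at $o$ \cite{GS69}, so its dimension is at least $\kappa$. Hence for every $s\in S$ the equations have a common zero on $Ko\times\{s\}$.

Every irreducible component of their zero set in $\Dv\times S$ has codimension at most $\kappa$. For $s$ outside a proper Zariski closed subset of $S$, the common zero just found lies on a component which projects onto $S$. Now apply Theorem \ref{thm:main} to these components.
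\end{proof}

The next statement has the form of the conjecture in \cite{EZ}, whose broadness condition reduces to $\dim V\ge\dim D$ when the group is $\Q$-simple. Call an irreducible subvariety $W\subset S$ \emph{free} if it lies in no proper weakly special subvariety. Equivalently, the restriction of $\mathbb V$ to the smooth locus of $W$ has the same connected algebraic monodromy group as $\mathbb V$.

\begin{cor}\label{cor:free}
Suppose that $\mathbb V$ has level at least three, that $\bG$ is $\Q$-simple, and that $\phi$ has discrete fibers. Let $V\subset\Dv\times S$ be an irreducible closed subvariety with $\dim V\ge\dim D$ whose projection to $S$ is free. Then $V\cap E$ is Zariski dense in $V$ if and only if $V$ meets $D\times S$.
\end{cor}
\begin{proof}
Let $W$ be the smooth locus of the projection. The variation $\mathbb V|_W$ has the same group, domain and level as $\mathbb V$, and its invariant $\kappa$ is $\dim W$. The part of $V$ above $W$ has codimension $\dim D+\dim W-\dim V\le\dim W$ in $\Dv\times W$. It is Euclidean dense in $V$, so it meets $D\times W$ if $V$ meets $D\times S$. Now apply Theorem \ref{thm:main}.
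\end{proof}

\begin{exmp}
Let $S$ parametrize the smooth hypersurfaces of degree $e$ in $\PP^{n+1}$, where $n\ge3$ and $e\ge n+2$, and let $\mathbb V$ be the primitive middle cohomology. The group $\bG$ is simple, of orthogonal or symplectic type, and the level is at least three \cite[Corollary 1.6]{BKU24}. By Griffiths' infinitesimal Torelli theorem, $\kappa$ is the number of moduli,
\[\kappa=\binom{n+e+1}{e}-(n+2)^2.\]
So any $\kappa$ homogeneous equations of positive degree in the Pl\"ucker coordinates of the Hodge filtration are satisfied, for a suitable integral marking, by a dense set of hypersurfaces.

For quintic threefolds we have $\kappa=101$. The periods of the holomorphic $3$-form in an integral symplectic basis give a point of $\PP^{203}$, and the corresponding map $\Dv\to\PP^{203}$ is a fiber bundle with irreducible fibers. The image of $D$ is the set of positive lines for a Hermitian form of signature $(102,102)$. It contains a linear $\PP^{101}$, so it meets every irreducible subvariety $Y\subset\PP^{203}$ of codimension at most $101$. Apply Theorem \ref{thm:main} to the preimage of $Y$ in $\Dv\times S$. We conclude that period vectors of marked smooth quintics are Zariski dense in \emph{every} such $Y$, and that the quintics which occur are Euclidean dense in $S$.
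\end{exmp}

\subsection{Sharpness}
\begin{exmp}\label{ex:codim}
The bound on the codimension cannot be raised for any $\mathbb V$ of level at least three. Choose $i$ such that $\phi_i$ has generic rank $\kappa$. Since $\phi_i$ is horizontal, $\kappa<\dim D_i$. Let $Z\subset\Dv$ be the preimage of an irreducible subvariety of codimension $\kappa+1$ in $\Dv_i$ which meets $D_i$. The projection of $E$ to $D_i$ is a countable union of manifolds of dimension at most $\kappa$. So for almost every $g\in\bG(\C)$ close to the identity, $gZ\times S$ meets $D\times S$ but is disjoint from $E$.
\end{exmp}

\begin{exmp}\label{ex:level}
The bound on the level cannot be lowered. Let $S$ parametrize the smooth surfaces of degree $4$, respectively $5$, in $\PP^3$. The level is $1$, respectively $2$, and $\kappa$ is $19$, respectively $40$. Let $v$ be an integral class of negative square in primitive cohomology, and let $Z\subset\Dv$ be the locus where $v\in F^1$. Then $Z$ meets $D$ and has codimension $h^{2,0}$, which is $1$, respectively $4$. However, $(Z\times S)\cap E$ projects into the locus of surfaces with a primitive integral Hodge class of square $v^2$. This is a proper algebraic subset of $S$ by \cite{CDK95} and the Noether--Lefschetz theorem.
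\end{exmp}

\end{document}
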